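\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\Eb{\overline{\mathbb{E}}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{On the slow entropy of polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the billiard flow in a topologically typical polygon has upper polynomial slow entropy exactly $3$. No polygon has a larger value: the metric complexity of the billiard map and of the billiard flow is always at most cubic. We also compute the slow entropy of the flow in every rational polygon. It equals $1$ for the integrable tables and $3$ for all the others.
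\end{abstract}
\maketitle

\section{Introduction}
How many orbits are needed to describe most of the motion in a polygon? Boldrighini, Keane and Marchetti showed that the Liouville measure has zero entropy \cite{BKM}, and Katok showed that the number $p(n)$ of codes of length $n$ grows subexponentially \cite{Ka}. In a rational polygon $p(n)$ has order $n^3$, by the work of Masur \cite{Ma} and of Cassaigne, Hubert and Troubetzkoy \cite{CHT}. Krueger, Nogueira and Troubetzkoy proved that $p(n)=n^{3+o(1)}$ along a subsequence in a topologically typical polygon \cite{KNT}.

The growth of $p(n)$ is not an invariant of measurable isomorphism. To get an invariant one discards a set of small measure and identifies orbits which agree most of the time. This gives the metric complexity of Ferenczi \cite{Fe}, or the slow entropy of Katok and Thouvenot \cite{KT}; see the survey \cite{KKW}. The bound obtained in \cite{KNT} for the metric complexity of an arbitrary polygon is $n^{6+o(1)}$.

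Lower bounds are harder. Two orbits separated by a corner may come together again, so counting corners or cells is not enough. Slow entropy has been computed for unipotent flows \cite{KVW} and for a class of interval exchanges \cite{COVZ}. Weak mixing holds in a typical polygon by Chaika and Forni \cite{CF}, and it has been announced for all irrational triangles \cite{OA}. It forces the metric complexity to be unbounded, but gives no rate. We know of no earlier irrational polygon shown to have positive polynomial slow entropy.

In this article we find the exact exponent. It is at most $3$ for every polygon (Theorem \ref{t1}), and the flow in a typical polygon attains this value (Theorem \ref{t2}). So does the flow in every non-integrable rational polygon (Theorem \ref{t3}). Thus, for these flows, the cubic growth survives every measurable change of coordinates.

The lower bounds come from an estimate valid on every translation surface of genus at least two (Theorem \ref{t4}). We first show that spectral measures are spread out at most scales. This limits the number of time shifts under which two orbits can be correlated. A homological argument then shows that correlated orbits have almost the same direction. The estimate holds for every positive level of correlation, and this is what allows us to pass to irrational polygons.

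The link between concentration of spectrum and integer cohomology classes is due to Veech \cite{Ve}. It underlies the weak mixing theorems of \cite{AF,AD,ACF} and the spectral estimates of \cite{BuS,Fo2}. Our drift argument uses an additive Margulis function in the spirit of \cite{BS}, and Lemma \ref{l:fourier} is a multiscale entropy argument in the spirit of \cite{Ho}. Approximation by rational polygons goes back to \cite{ZK,KMS}.

\section{Background material}
\subsection{Polygonal billiards}
Polygons are simple, and the space of $\ell$-gons is topologized by the positions of the vertices. The \emph{billiard flow} $\phi_t$ in $Q$ preserves the normalized Liouville measure $\mu$ on $Q\times S^1$. The \emph{billiard map} preserves a probability measure $\mu_0$, proportional to $dy\,d\theta$ in the usual coordinates on oriented lines. An \emph{$n$-cell} is the set of points of its phase space having a given code of length $n$.

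Suppose that $Q$ is \emph{rational}, with angles $\pi m_i/n_i$ in lowest terms, and let $N$ be the least common multiple of the $n_i$. Then $2N$ copies of $Q$ form a translation surface $X$, the \emph{unfolding}, with cone angles $2\pi m_i$. It has an isometry whose derivative is the rotation by $2\pi/N$. Let $\phi^\theta_t$ be the flow on $X$ in direction $\theta$. The billiard flow is isomorphic to $\phi_t(p,\theta)=(\phi_t^\theta p,\theta)$ on $X\times I$, where $I$ is an interval of length $\pi/N$. For almost every $\theta$ the flow $\phi^\theta$ is ergodic \cite{KMS}. We call $Q$ \emph{integrable} if all $m_i=1$, that is, if $X$ is a torus.

\subsection{Metric complexity and slow entropy}
For a finite measurable partition $\xi$ of the phase space let
$$d_T(z,z')=\frac1T\,\big|\{t\in[0,T]:\xi(\phi_tz)\ne\xi(\phi_tz')\}\big|.$$
Let $P_Q(\xi,T,\e)$ be the least number of measurable sets of $d_T$-diameter at most $\e$ whose union has measure at least $1-\e$. The \emph{upper slow entropy} is
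$$\overline h(Q)=\sup_\xi\ \lim_{\e\to0}\ \limsup_{T\to\infty}\frac{\log P_Q(\xi,T,\e)}{\log T},$$
and the \emph{lower slow entropy} $\underline h(Q)$ is defined with $\liminf$. Both are isomorphism invariants. We do not decompose $\mu$ into ergodic components.

\subsection{Teichm\"uller discs}\label{s:disc}
Let $X$ be a translation surface of area one and genus $g\ge2$, with set of cone points $\Sigma$. To obtain $X_{\theta,t}$, rotate $X$ so that the direction $\theta$ becomes horizontal, then multiply horizontal lengths by $e^{-t}$ and vertical lengths by $e^t$. Up to rotation these surfaces form a hyperbolic plane $\D$ of curvature $-4$. The pair $(\theta\bmod\pi,t)$ gives polar coordinates about the origin $o$. For a bounded function $u$ of $(\theta,t)$ let
$$\Eb u=\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int u\,d\theta\,dt,$$
where $d\theta$ is normalized. The \emph{upper density} of a set is $\Eb$ of its indicator. We use the same term when $t$ runs over the integers.

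Each $\tau\in\D$ defines a Hodge norm $\|\cdot\|_\tau$ on $H=H^1(X,\R)$. Between two points at distance $d$, flat metrics and Hodge norms change by a factor of at most $e^d$. The classes of constant $1$-forms make up the \emph{tautological plane}, and we write $H^\perp$ for its symplectic complement. The splitting $v=v^{\rm taut}+v^\perp$ is independent of $\tau$ and is Hodge orthogonal. Let $H_\Z=H^1(X,\Z)$. We use three published results.

\begin{enumerate}
\item[(F1)] The closure $\mathcal M$ of $SL_2(\R)X$ is an immersed suborbifold, and it is the support of an ergodic invariant probability measure $\nu$. The surfaces $X_{\theta,t}$, with $(\theta,t)$ uniform in $S^1\times[0,T]$, equidistribute towards $\nu$ as $T\to\infty$ \cite[Theorems 2.1 and 2.6]{EMM}.
\item[(F2)] Over $\mathcal M$ the cohomology bundle has a flat subbundle $E$ which is defined over $\mathbb Q$, contains the tautological plane, and has no zero Lyapunov exponent. It is the sum of the Galois conjugates of $p(T\mathcal M)$; see \cite{Wr} and \cite[Corollary 1.3]{Fi}. Along $\D$ we regard $E$ as a fixed subspace of $H$.
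\item[(F3)] For $v\neq0$ the function $u(\tau)=\log\|v\|_\tau$ is real analytic and satisfies $\Delta u\ge2|\nabla u|^2$; see \cite[\S\S2--3]{Fo1} and \cite[\S2.6]{FMZ}.
\end{enumerate}

Let $A$ be the operator of averaging over circles of radius $1$ in $\D$, and put
$$\kappa(\tau)=\min_{v\in E\setminus0}\big(A\log\|v\|-\log\|v\|\big)(\tau)\in[0,1].$$
This defines a function on $\mathcal M$, continuous off the self-intersection locus, which is closed and null. If $\kappa$ vanishes at a surface, then by (F3) some $v\in E\setminus0$ has constant norm on its whole Teichm\"uller disc. Hence (F2) gives $\kappa>0$ almost everywhere, and (F1) gives
\begin{equation}\label{e:kappa}
\lim_{s\to0}\Eb\one_{\{\kappa\le s\}}=0 .
\end{equation}

Fix a rotation invariant compact set $\mathcal K\subset\mathcal M$ with non-empty interior which avoids the self-intersection locus. Let $\mathcal N\subset\D$ be its preimage. Put $\rho(\tau)=\dist(\tau,\mathcal N)$, and let $\tau\mapsto\hat\tau\in\mathcal N$ be a measurable choice of a nearest point. The surfaces with $\rho\le R$ lie in a compact rotation invariant set $\mathcal K_R\subset\mathcal M$. By ergodicity and (F1),
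\begin{equation}\label{e:rho}
\lim_{R\to\infty}\Eb\one_{\{\rho>R\}}=0 .
\end{equation}

\section{Statements of results}
\begin{theorem}\label{t1}
Let $Q$ be any polygon. For every $\xi$ and $\e$ we have $P_Q(\xi,T,\e)=O(T^3)$, so $\overline h(Q)\le3$. Moreover, a set of $\mu_0$-measure at least $1-\e$ is covered by at most $C_Q\,\e^{-2}n^3$ of the $n$-cells.
\end{theorem}

The second assertion bounds the metric complexity of the billiard shift by $O(n^3)$. Our main result is that the exponent $3$ is the typical one.

\begin{theorem}\label{t2}
For each $\ell\ge3$, the polygons with $\overline h(Q)=3$ contain a dense $G_\delta$ subset of the space of $\ell$-gons.
\end{theorem}

For rational polygons we obtain a complete classification.

\begin{theorem}\label{t3}
Let $Q$ be a rational polygon. If $Q$ is integrable then $\underline h(Q)=\overline h(Q)=1$. Otherwise $\underline h(Q)=\overline h(Q)=3$.
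\end{theorem}

We turn to the estimate behind both results. A \emph{linear character} of a translation surface is a function $\exp(2\pi i\int\alpha)$, where $\alpha$ is a constant $1$-form with integer periods. The constant function $1$ is always one of them. Given a real function $f$ on $X$ and points $z,z'\in X\times S^1$, let
$$\cor_T(z,z')=\frac1T\int_0^Tf(\phi_tz)f(\phi_tz')\,dt .$$

\begin{theorem}\label{t4}
Let $X$ be a translation surface of area one and genus at least two. Let $f:X\to[-1,1]$ be Lipschitz and orthogonal to all linear characters, and let $c,\delta\in(0,1)$. For all large $T$ there is a set $\Theta_T$ of directions, of measure at least $1-\delta$, with the following property. If $B\subset X\times\Theta_T$ is measurable and $\cor_T(z,z')\ge c$ for all $z,z'\in B$, then $B$ has measure at most $T^{-3+\delta}$.
\end{theorem}

Our lower bounds concern the flow, and we do not prove them for the billiard map. We also do not decide whether $\overline h(Q)=3$ for every irrational polygon.

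\section{The upper bound}
\begin{proof}[Proof of Theorem \ref{t1}]
We work on the double of $Q$, whose geodesic flow projects onto the billiard flow. A geodesic segment at distance at least $r$ from the vertices is the axis of an immersed Euclidean strip of half-width $r$.

We begin with the map. Let $D$ be the diameter of $Q$. The points whose first link passes within $r$ of a vertex have $\mu_0$-measure $O(r)$, and an orbit of length $D$ has a bounded number of links. So, outside a set of measure $Cnr$, the orbit of $z$ stays at distance $r$ from the vertices during $[-2D,(n+2)D]$.

A side crossed by this orbit during $[0,nD]$ crosses the whole strip, since its length is at most $D$ and its ends are vertices. Consider a line which differs from that of $z$ by at most $r/4$ in position and $r/(4(n+2)D)$ in direction. It stays in the strip, so it meets the same sides in the same order. Hence the $n$-cell of $z$ has measure at least $r^2/(C'n)$. Taking $r=\e/(Cn)$ proves the second assertion.

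For the flow, let $\eta>0$ be small and $r=\eta/T$. Remove the vectors whose orbit comes within $r$ of a vertex during $[-1,T+1]$; their measure is $O(\eta)$. Divide the directions into intervals of length $r/(10T)$. For each interval, tile the plane by rectangles of length $\eta$ and width $r/10$ aligned with its middle direction. Remove the resulting boxes which meet $\partial Q$; their measure is again $O(\eta)$. There remain $O(\eta^{-3}T^3)$ boxes. If a box contains a vector which was not removed, then all its orbits stay in one strip, at mutual distance $O(\eta)$, during $[0,T]$.

By Lusin's theorem $\xi$ is locally constant on a compact set $\mathcal C$ of measure at least $1-\e^2/8$ which avoids $\partial Q$. Outside a set of measure $\e/4$, orbits spend a proportion at most $\e/2$ of $[0,T]$ off $\mathcal C$. If $\eta$ is small, any two remaining points in one box therefore satisfy $d_T\le\e$.
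\end{proof}

\section{Spectral measures of translation flows}
In this section and the next, $X$ and $f$ are as in Theorem \ref{t4}. Let $\sigma_\theta$ be the spectral measure of $f$ for $\phi^\theta$, so that
$$\langle f\circ\phi_s^\theta,f\rangle=\int e^{2\pi i\lambda s}d\sigma_\theta(\lambda).$$
For a measure $\sigma$ on $\R$ write $\sigma(\lambda,r)=\sigma([\lambda-r,\lambda+r])$. We say that $\lambda$ is \emph{$K$-concentrated at scale $r$} if
$$\sigma(\lambda,r/K)\ge(1-1/K)\,\sigma(\lambda,r).$$

\begin{proposition}\label{p:spread}
For every $\eta>0$ there is $K\ge 2$ such that
$$\limsup_{n\to\infty}\frac1n\sum_{j=1}^n\int\sigma_\theta\{\lambda:\lambda\text{ is $K$-concentrated at scale }2^{-j}\}\,d\theta\le\eta .$$
\end{proposition}

We will show that concentration makes $f$ correlate with functions which are almost linear characters, and that such correlation is rare.

\subsection{Almost linear characters}
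For each $\zeta\in\mathcal N$ choose a triangulation of the corresponding surface by saddle connections, with uniformly bounded geometry. Choose also a linear map $v\mapsto\omega_\zeta(v)$ which represents each $v\in H^\perp$ by a closed form, constant on each triangle. By compactness we can arrange that $|\omega_\zeta(v)|\le C\|v\|_\zeta$ pointwise, and that these choices are measurable in $\zeta$. Fix $p_0\in\Sigma$. For $k\in H_\Z$ put
$$e_{k,\zeta}(p)=\exp\Big(2\pi i\int_{p_0}^p\big(k^{\rm taut}+\omega_\zeta(k^\perp)\big)\Big),\qquad a_k(\zeta)=\langle f,e_{k,\zeta}\rangle .$$
By our hypothesis on $f$, we have $a_k=0$ whenever $k^\perp=0$.

\begin{lemma}\label{l:bessel}
There are $\delta_0,C>0$ such that the following hold for all $\zeta,\zeta'\in\mathcal N$.
\begin{enumerate}
\item[(i)] If $k\in H_\Z$ and $\|k^\perp\|_\zeta\le\delta_0$, then $k\in E$.
\item[(ii)] $\sum_{\|k^\perp\|_\zeta\le\delta_0}|\langle u,e_{k,\zeta}\rangle|^2\le C\|u\|^2$ for all $u\in L^2(X)$.
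\item[(iii)] If $d=\dist(\zeta,\zeta')$ and $r\le\delta_0e^{-2d}$, then
$$\Big(\sum_{\|k^\perp\|_\zeta\le r}|a_k(\zeta')-a_k(\zeta)|^2\Big)^{1/2}\le Cre^{2d}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Over $\mathcal K$ the symplectic annihilator of $E$ is spanned by integer classes of bounded norm. The intersection of $k$ with such a class equals that of $k^\perp$. It is an integer of size $O(\delta_0)$, hence zero.

(ii) Non-zero integer classes have norm bounded below on $\mathcal K$. For small $\delta_0$, the classes in the sum therefore have uniformly separated tautological parts. On each triangle the $e_{k,\zeta}$ are then plane waves with uniformly separated frequencies. Such a family satisfies Bessel's inequality on a bounded set.

(iii) Let $v_1,\dots,v_{2g-2}$ be a $\|\cdot\|_\zeta$-orthonormal basis of $H^\perp$. The exact form $\omega_{\zeta'}(v_j)-\omega_\zeta(v_j)$ has size $O(e^{2d})$ in the metric $\zeta$. So its primitive $u_j$ vanishing at $p_0$ satisfies $|u_j|\le Ce^{2d}$. If $k^\perp=\sum x_jv_j$, then $|x_j|\le r$ and
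$$e_{k,\zeta'}=e_{k,\zeta}\exp\Big(2\pi i\sum_jx_ju_j\Big).$$
Expand the exponential and apply (ii) to $f$ times each monomial in the $u_j$. This gives the bound $C(\exp(Cre^{2d})-1)$.
\end{proof}

\subsection{A drift argument}
Define
$$W_\delta(\tau)=\sum_{\|k^\perp\|_\tau\le\delta}|a_k(\hat\tau)|^2 .$$
By Lemma \ref{l:bessel}(ii) this function is uniformly bounded on $\{\rho\le R\}$ once $\delta\le\delta_0e^{-R}$.

\begin{lemma}\label{l:drift}
For every $R$ we have $\lim_{\delta\to0}\Eb\big[\one_{\{\rho\le R\}}W_\delta\big]=0$.
\end{lemma}

\begin{proof}
Fix $\e\in(0,1)$, $R_1\ge R+1$ and a large $D$. The constants $C$ below do not depend on these choices.

Put $b_k=a_k(\hat o)$ for all but finitely many of the $k$ with $\|k^\perp\|_{\hat o}\le\delta_0$, and $b_k=0$ for all other $k$. Choose the finite set so that $\sum|b_k|^2\le\e$. Let $\alpha_k(\tau)=a_k(\hat\tau)-b_k$. For $k\in E\cap H_\Z$ with $k^\perp\ne0$ let
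$$D_k(\tau)=-\log\|k^\perp\|_\tau,\qquad \rho^*=\max(\rho,R_1),\qquad d_k=D_k-6\rho^* .$$
The function $D_k$ is $1$-Lipschitz and $d_k$ is $7$-Lipschitz. Let $\psi$ be the convex $C^1$ function with $\psi=0$ on $(-\infty,D]$, $\psi''=1/D$ on $[D,2D]$, and $\psi'=1$ on $[2D,\infty)$. Summing over these $k$, put
$$\Phi(\tau)=\sum_k|\alpha_k(\tau)|^2\,\psi(d_k(\tau))\ge0 .$$
At $\tau=o$ only finitely many terms are non-zero, so $\Phi(o)<\infty$.

\emph{Increments.} Let $\dist(\tau,\tau')\le1$ and write $\rho^*=\rho^*(\tau)$. Then $\dist(\hat\tau,\hat\tau')\le2\rho^*+2$. Only the classes with $d_k(\tau)\ge D-7$ contribute to $\Phi(\tau)$ or to $\Phi(\tau')$. They satisfy $D_k(\hat\tau)\ge D-7+5\rho^*$. By Lemma \ref{l:bessel}(ii), the sum of $|\alpha_k(\tau)|^2$ over them is at most $C$.

Consider those with $D_k(\hat\tau)\in[j,j+1)$. For them $\psi(d_k(\tau'))\le j+\rho^*+2$. By Lemma \ref{l:bessel}(iii), the differences $\alpha_k(\tau')-\alpha_k(\tau)$ have $\ell^2$-norm at most $Ce^{4\rho^*-j}$. Since
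$$\sum_{j\ge D-8+5\rho^*}(j+\rho^*+2)\,e^{4\rho^*-j}\le\frac CD,$$
we obtain
\begin{equation}\label{e:incr}
\Big|\Phi(\tau')-\sum_k|\alpha_k(\tau)|^2\psi(d_k(\tau'))\Big|\le\frac CD .
\end{equation}
In particular $|\Phi(\tau')-\Phi(\tau)|\le C$, and $\Phi$ is locally bounded.

\emph{Drift.} Suppose $\rho(\tau)\le R_1-1$, so that $\rho^*$ is constant on the unit ball about $\tau$. As $k^\perp\in E$, we have $(Ad_k-d_k)(\tau)\le-\kappa(\tau)$. Taylor's formula and \eqref{e:incr} give
$$(A\Phi-\Phi)(\tau)\le-\kappa(\tau)\sum_{d_k(\tau)\ge2D}|\alpha_k(\tau)|^2+\frac CD .$$
Let $\delta=e^{-2D-6R_1}$. If $\rho(\tau)\le R$, then by Lemma \ref{l:bessel}(i) the last sum is at least $\frac12W_\delta(\tau)-\e$. Thus on all of $\D$,
\begin{equation}\label{e:drift}
\kappa\,\one_{\{\rho\le R\}}W_\delta\le-2(A\Phi-\Phi)+2\e+\frac CD+C\one_{\{\rho>R_1-1\}} .
\end{equation}

\emph{Averaging.} The function $G=\log\coth t$ is the Green function of $\D$ with pole at $o$. So $G_T=(G-\log\coth T)^+$ has compact support and is subharmonic away from $o$. Hence $AG_T-G_T\ge0$ on $\{t>1\}$, while $AG_T-G_T\ge-G$ everywhere. Since $A$ is symmetric,
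$$\int_\D G_T\,(A\Phi-\Phi)=\int_\D(AG_T-G_T)\,\Phi\ge-\int_{\{t\le1\}}G\,\Phi .$$
The right side is finite and independent of $T$. The area element is a constant multiple of $\sinh 2t\,dt\,d\theta$, and $\int_0^\infty|G_T\sinh2t-\one_{[0,T]}|\,dt=O(1)$. As $A\Phi-\Phi$ is bounded, it follows that $\Eb[-(A\Phi-\Phi)]\le0$.

Now apply $\Eb$ to \eqref{e:drift}. Let $D\to\infty$, then $R_1\to\infty$ using \eqref{e:rho}, and then $\e\to0$. Since $W_\delta$ is monotone in $\delta$, we get $\Eb[\kappa\one_{\{\rho\le R\}}W_\delta]\to0$ as $\delta\to0$. The lemma follows from \eqref{e:kappa}.
\end{proof}

\subsection{Concentration produces almost linear characters}
Let $U_x$ and $V_y$ be the unitary operators induced by the horizontal and vertical flows of $X_{\theta,t}$. In this subsection $dx$ is the horizontal form of that surface, and $\tau=(\theta,t)$.

\begin{lemma}\label{l:poincare}
Given $R$ and $\delta>0$, there is $\e>0$ with the following property. Suppose that $\rho(\tau)\le R$, $\lambda\in\R$, $\|u\|=1$, and
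\begin{equation}\label{e:almost}
\int_{-1}^1\big(\|U_su-e^{2\pi i\lambda s}u\|^2+\|V_su-u\|^2\big)\,ds\le\e .
\end{equation}
Then some $k\in H_\Z$ satisfies $\|k-\lambda[dx]\|_\tau\le\delta$ and $|\langle u,e_{k,\hat\tau}\rangle|\ge1/2$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\e\to0$, and we may assume that the surfaces converge. A horizontal segment of length $2$ spends time $O(r)$ in the $r$-neighbourhood of $\Sigma$. By \eqref{e:almost}, the integral of $|u|^2$ over this neighbourhood is therefore $O(r)+o(1)$. Fix $r$ so small that this integral and the area of the neighbourhood are eventually below $1/100$.

On the limit surface, cover the complement of the neighbourhood by finitely many small open rectangles disjoint from $\Sigma$. Their union is connected and carries the homology of $X$. The surfaces of the sequence contain rectangles with the same pattern of overlaps.

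By \eqref{e:almost}, on each rectangle $ue^{-2\pi i\lambda x}$ is within $o(1)$ of a constant in $L^2$. Comparing on the overlaps shows that these constants have the same modulus up to $o(1)$. This modulus is at least $9/10$, by the choice of $r$. Following a chain of rectangles around each loop $\beta$ of a homology basis gives $\exp(2\pi i\lambda\int_\beta dx)\to1$. Hence $\|k-\lambda[dx]\|_\tau\to0$ for suitable $k\in H_\Z$.

The form defining $e_{k,\hat\tau}$ differs from $\lambda\,dx$ by $(k-\lambda[dx])^{\rm taut}+\omega_{\hat\tau}(k^\perp)$, which tends to zero uniformly. So on the union of the rectangles $u\,\overline{e_{k,\hat\tau}}$ is within $o(1)$ of a single constant, of modulus at least $9/10$. This gives $|\langle u,e_{k,\hat\tau}\rangle|\ge1/2$ eventually, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:spread}]
Let $\sigma$ be the spectral measure of $f$ for $U_x$. It is the image of $\sigma_\theta$ under $\lambda\mapsto e^t\lambda$. Fix $R$, $\eta$ and a small $\delta$. We claim that the following holds when $q$ and $t$ are large. If $\rho(\tau)\le R$ and
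\begin{equation}\label{e:atoms}
\sigma\{\lambda:\sigma(\lambda,1/q)\ge(1-1/q)\,\sigma(\lambda,q)\}\ge\eta,
\end{equation}
then $W_\delta(\tau)\ge\eta/100$.

The claim implies the proposition. By \eqref{e:rho} and Lemma \ref{l:drift}, we can choose $R$ and then $\delta$ so that \eqref{e:atoms} holds only on a set of upper density at most $\eta$. Take $K=2q^2$. If $\lambda$ is $K$-concentrated for $\sigma_\theta$ at scale $2^{-j}$, and $2^{-j}e^t\in[q,2q)$, then $e^t\lambda$ lies in the set appearing in \eqref{e:atoms}. These intervals of $t$ have equal length and tile a half-line. So the limit superior in the proposition is at most $2\eta$.

We now prove the claim. By the covering lemma for intervals, there are finitely many points $\lambda_j$ of the set in \eqref{e:atoms} such that the intervals $I_j=[\lambda_j-q,\lambda_j+q]$ are disjoint and $\sum\sigma(I_j)\ge\eta/3$. Write $f=h_j+h_j'+h_j''$, where the terms are the spectral projections of $f$ on $[\lambda_j-1/q,\lambda_j+1/q]$, on the rest of $I_j$, and on $\R\setminus I_j$. Then
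\begin{equation}\label{e:split}
\sum_j\|h_j\|^2\ge\frac\eta4,\qquad\sum_j\|h_j'\|^2\le\frac1q,\qquad\sum_j\int_{\R\setminus I_j}\frac{d\sigma(\lambda)}{|\lambda-\lambda_j|^2}\le\frac C{q^2}.
\end{equation}

Let $L=q^{-1/2}$ and $f_j=\frac1L\int_0^Le^{-2\pi i\lambda_jx}U_xf\,dx$. The spectral multiplier of this average is $1+O(L|\lambda-\lambda_j|)$, and its modulus is at most $\min(1,1/(L|\lambda-\lambda_j|))$. So \eqref{e:split} gives $\sum\|f_j-h_j\|^2\le C/q$.

The $\lambda_j$ are $1/L$-separated. Applying Bessel's inequality on $[0,L]$ at each point of $X$, we get for $|y|\le1$
$$\sum_j\|V_yf_j-f_j\|^2\le C\sup_{0\le x\le L}\|V_yU_xf-U_xf\|^2\le C(L+e^{-2t}).$$
For the last inequality, note that the two flows commute outside a set of area $O(|xy|)$, and that $|V_yf-f|\le Ce^{-t}$ because $f$ is Lipschitz on $X$.

Thus $\sum\|V_yh_j-h_j\|^2$ is small for $|y|\le1$. So is $\sum\|U_xh_j-e^{2\pi i\lambda_jx}h_j\|^2$ for $|x|\le 1$, by the definition of $h_j$. After discarding indices for which $\sum\|h_j\|^2\le\eta/8$, Lemma \ref{l:poincare} applies to each $h_j/\|h_j\|$. It gives classes $k_j$, which are distinct because the $\lambda_j$ are separated, and which satisfy $\|k_j^\perp\|_\tau\le\delta$. With $e_j=e_{k_j,\hat\tau}$ we have
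$$\sum_j|\langle h_j,e_j\rangle|^2\ge\eta/32 .$$

The function $e_j$ is Lipschitz, and its horizontal derivative differs from $2\pi i\lambda_je_j$ by at most $C_R$. Hence
$$|\langle h_j'',e_j\rangle|^2\le C_R\int_{\R\setminus I_j}|\lambda-\lambda_j|^{-2}d\sigma .$$
By \eqref{e:split}, the contributions of $h_j'$ and $h_j''$ to $a_{k_j}(\hat\tau)=\langle f,e_j\rangle$ are small in $\ell^2$. So $W_\delta(\tau)\ge\eta/100$ for large $q$.
\end{proof}

\section{Counting correlated orbits}
\subsection{Large Fourier coefficients}
Let $\sigma$ be a measure on $\R$ of mass at most one, and fix $c_1\in(0,1)$ and $K\ge2$. Call an integer $j$ \emph{bad} if the points which are $K$-concentrated at scale $2^{-j-2}$ have $\sigma$-measure greater than $c_1^2/2$.

\begin{lemma}\label{l:fourier}
For every $\gamma>0$ there is $n_0=n_0(c_1,K,\gamma)$ with the following property. Let $\|h\|_{L^2(\sigma)}\le1$, and let $S$ be a subset of a half-open interval of length $2^{j_0+n}$, with $n\ge n_0$, such that
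$$\Big|\int e^{2\pi i\lambda s}h\,d\sigma\Big|\ge c_1\qquad(s\in S).$$
If $b$ of the integers in $(j_0,j_0+n]$ are bad, then $S$ is covered by at most $2^{b+\gamma n}$ intervals of length $2^{j_0}$.
\end{lemma}

\begin{proof}
Multiplying $h$ by an exponential, we may assume that $S\subset[0,2^{j_0+n})$. Choose one point in each of the $N$ dyadic intervals of length $2^{j_0}$ which meet $S$, and let $s$ be uniformly distributed on these points. Choose $\chi(s)$ of modulus one with $\chi(s)\int e^{2\pi i\lambda s}h\,d\sigma\ge c_1$. Let $\mathcal D_j$ be the partition into dyadic intervals of length $2^j$, and put
$$M_j(\lambda)=\E\big[\chi(s)e^{2\pi i\lambda s}\mid\mathcal D_j\big].$$
Then $|M_j|\le1$. On every atom $\int M_jh\,d\sigma\ge c_1$, so $\int|M_j|^2d\sigma\ge c_1^2$. Let $J=\lceil\log_2n\rceil$ and $\Delta_j^2=\E\int|M_j-M_{j-J}|^2d\sigma$. Martingale increments are orthogonal, so $\sum_j\Delta_j^2\le J$.

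Fix a level $j$ which is not bad, and put $r=2^{-j-2}$. Consider the measure
$$\one_{\{|\lambda-\lambda'|\le r\}}\,\frac{d\sigma(\lambda)\,d\sigma(\lambda')}{\sigma(\lambda,r)} .$$
Its first marginal is $\sigma$. Its second marginal is at most $2\sigma$, as one sees by treating $\lambda\le\lambda'$ and $\lambda>\lambda'$ separately. Norms below are $L^2$ norms in all variables. When $|\lambda-\lambda'|\le r$,
$$\big|M_{j-J}(\lambda')-e^{2\pi i(\lambda'-\lambda)s}M_{j-J}(\lambda)\big|\le2^{1-J}.$$
Therefore $\|M_j(\lambda')-e^{2\pi i(\lambda'-\lambda)s}M_j(\lambda)\|\le3\Delta_j+2^{1-J}$. Let $s'$ be a copy of $s$, conditionally independent given $\mathcal D_j$. Subtracting the same estimate for $s'$ gives
$$\big\|M_j(\lambda)\big(e^{2\pi i(\lambda'-\lambda)(s-s')}-1\big)\big\|\le6\Delta_j+2^{2-J}.$$

We bound the left side from below. Since $|\lambda'-\lambda||s-s'|\le1/4$, the bracket has modulus at least $4|\lambda'-\lambda||s-s'|$. On every atom, the points $\lambda$ which are not concentrated carry at least $c_1^2/2$ of $\int|M_j|^2d\sigma$. For such $\lambda$ we have $|\lambda'-\lambda|>r/K$ with conditional probability at least $1/K$. Writing $v_j=4^{-j}\E|s-s'|^2$, we conclude that
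$$\frac{c_1^2}{2K^3}\,v_j\le(6\Delta_j+2^{2-J})^2 .$$
So the sum of $v_j$ over the levels in $(j_0,j_0+n]$ which are not bad is at most $C_1\log n$, with $C_1=C_1(c_1,K)$.

Fix an integer $q\ge1$. The conditional entropy $H(\mathcal D_{j-q}\mid\mathcal D_j)$, in base two, is at most $q$. It is also at most $C+4^qv_j$, because an integer random variable of variance $V$ has entropy at most $C+V$. The sum of these entropies over $(j_0,j_0+n]$ is at least $q\log_2N-q^2$. Hence
$$\log_2N\le b+\frac{Cn}q+4^qC_1\log n+q .$$
Choose $q>2C/\gamma$, and then $n_0$ large.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
Let $\e>0$ be small and put $\gamma=1/(8g)$. By \eqref{e:rho}, choose $R$ such that $\{\rho>R\}$ has upper density less than $\e^2/3$. We discard the orbits which meet $\Sigma$.

\subsubsection*{Step 1: squares}
Let $w>0$ be small, with $1/w$ an integer. A \emph{piece} is a geodesic segment of $X_{\theta,t}$ with slope at most $10$ in absolute value and horizontal extent between $w/2$ and $w$.

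When $\rho(\theta,t)\le R$, choose a $w$-dense set in the complement of the $40w$-neighbourhood of $\Sigma$, with at most $N_0=N_0(R,w)$ points. For small $w$ these points are the centres of embedded squares $\Pi_i=[-20w,20w]^2$. Call a piece \emph{covered} if it starts within distance $w$ of a centre. It then lies in the corresponding square.

Each visit of a geodesic to the $40w$-neighbourhood of $\Sigma$ has length at most $80w$, and successive visits are a definite distance apart. So among $1/w$ or more consecutive pieces of a geodesic, the proportion which are not covered is at most $C_Rw$. Fix $w\le c/20$ so that this proportion is at most $c/10$.

Let $F_i$ be the restriction of $f$ to the horizontal axis of $\Pi_i$. Since $f$ is Lipschitz on $X$, we have $f(x,y)=F_i(x)+O(e^{-t})$ on $\Pi_i$. For measurable $G:[0,w]\to[-1,1]$ let
$$S_i(G)=\Big\{u\in[-5w,5w]:\frac1w\int_0^wF_i(u+x)G(x)\,dx\ge\frac c5\Big\}.$$
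Let $\tilde G$ equal $w^{-2}G(x)$ on $[0,w]^2\subset\Pi_i$ and zero elsewhere, so that $\|\tilde G\|\le1/w$. The average above equals $\langle f\circ\phi^\theta_{ue^t},\tilde G\rangle+O(e^{-t})$. By the spectral theorem, for large $t$ the set $e^tS_i(G)$ satisfies the hypothesis of Lemma \ref{l:fourier} with $\sigma=\sigma_\theta$ and $c_1=cw/10$.

By Proposition \ref{p:spread}, choose $K$ so that the pairs $(\theta,j)$ with $j$ bad for $\sigma_\theta$ have upper density less than $\gamma\e^2/3$.

\subsubsection*{Step 2: positions}
Let $T$ be large, and suppose that $\theta$ satisfies the following conditions.
\begin{enumerate}
\item[(a)] At most $\e\log_2T$ of the integers in $[1,\log_2T+1]$ are bad for $\sigma_\theta$.
\item[(b)] $\rho(\theta,t)\le R$ for some $t\in[(1-\e)\log T,\log T]$.
\end{enumerate}
We claim that for every measurable $G:[0,T]\to[-1,1]$,
\begin{equation}\label{e:position}
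{\rm area}\Big\{p:\frac1T\int_0^Tf(\phi_s^\theta p)G(s)\,ds\ge c\Big\}\le T^{-1+4\e}.
\end{equation}

Take $t$ as in (b). Cut $[0,T]$ into windows of length $we^t$ and a shorter remainder. Let $p$ belong to the set in \eqref{e:position}. In a proportion at least $c/4$ of the windows, the orbit of $p$ is a covered piece and the average of $f(\phi_s^\theta p)G(s)$ is at least $c/2$. At the start of such a window the orbit lies in a set $S_i(G')\times[-w,w]\subset\Pi_i$, where $G'$ is the rescaled restriction of $G$ to the window.

Lemma \ref{l:fourier}, with $j_0=0$ and with $\e$ in place of $\gamma$, shows that $S_i(G')$ has length at most $Ce^{-t}T^{2\e}\le CT^{-1+3\e}$. Since the flow preserves area, Markov's inequality gives \eqref{e:position}.

\subsubsection*{Step 3: directions}
Let $n\ge n_0(c_1,K,\gamma)$ be large and put $L=C_22^{2\gamma n}$. The constant $C_2$ is chosen below and does not depend on $n$.

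Let $\Omega$ be the set of surfaces in $\mathcal K_R$ having an integer homology class which is represented by a cycle of length at most $100L$, and whose holonomy $(x,y)$ satisfies $|x|\le2^{2-n}$ and $|y|\ge1$. This set is closed. A surface in $\mathcal K_R$ has $O(L^{2g})=O(2^{n/2})$ classes of that length. Each of them satisfies the holonomy condition for a set of rotations of measure $O(2^{-n})$. As $\nu$ is rotation invariant, $\nu(\Omega)=O(2^{-n/2})$. Fix $n$ so that $\nu(\Omega)<\e^2/3$.

Call $(\theta,t)$ \emph{good} if the following hold:
\begin{itemize}
\item $t$ exceeds a large constant, and $\rho(\theta,t)\le R$;
\item $X_{\theta,t}\notin\Omega$;
\item at most $\gamma n$ of the integers in $(j-n,j]$ are bad for $\sigma_\theta$, where $j=\lceil t/\log2\rceil$.
\end{itemize}
By (F1) and our choices, the pairs which are not good have upper density less than $\e^2$.

Let $(\theta,t)$ be good, and let $z,z'$ have directions $\theta,\theta'$. We claim that
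\begin{equation}\label{e:direction}
\tfrac14\le e^{2t}|\theta-\theta'|\le4\ \text{ and }\ T\ge Le^t\quad\Longrightarrow\quad\cor_T(z,z')<c .
\end{equation}
Suppose not. Passing to a subinterval, we may assume that $Le^t\le T\le2Le^t$. On $X_{\theta,t}$ the orbit of $z$ is horizontal, and that of $z'$ has slope between $1/4$ and $5$ in absolute value. The ratio of their horizontal speeds is $1-O(e^{-4t})$. The errors caused by this are $o(1)$ as $t\to\infty$, even in the original metric.

Cut $[0,T]$ into windows as in Step 2. In a proportion at least $c/5$ of them, both orbits are covered pieces and their correlation is at least $c/2$. For such a window let $\Pi_i,\Pi_{i'}$ be the two squares, and let $u,u'\in[-w,w]$ be the abscissas of the two starting points. Then
$$\frac1w\int_0^wF_i(u+x)F_{i'}(u'+x)\,dx\ge\frac c2-o(1).$$
Choose $u_0$ in the grid $(cw/10)\Z$ within $cw/10$ of $u$. Translating the interval of integration by $u_0-u$ changes the average by at most $c/5$. Hence
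$$u'-u+u_0\in S_{i'}\big(F_i(u_0+\cdot)\big).$$

By Lemma \ref{l:fourier}, each set on the right is covered by $2^{2\gamma n}$ intervals of length $2^{1-n}$. So these windows fall into at most $C2^{2\gamma n}$ groups. Within a group $i$ and $i'$ are fixed, and $u'-u$ varies by at most $2^{1-n}$. If $C_2$ is large, some group contains $10/w$ windows. Two of them start at times differing by $\Delta e^t$, with $9\le\Delta\le2L$.

Close the portion of the orbit of $z$ between these two times by a segment in $\Pi_i$. Close that of $z'$ by a segment in $\Pi_{i'}$. We get loops $\beta,\beta'$ of total length at most $100L$. The horizontal holonomy of $\beta'-\beta$ is, up to sign and $o(1)$, the change in $u'-u$. So it is at most $2^{2-n}$ in absolute value. The vertical holonomy is at least $\Delta/4-4w-o(1)\ge1$ in absolute value. Thus $X_{\theta,t}\in\Omega$. This contradiction proves \eqref{e:direction}.

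\subsubsection*{Step 4: conclusion}
Call $j$ \emph{exceptional} for $\theta$ if $(\theta,t)$ is not good for any $t\in[j\log2,(j+1)\log2]$. Let $m=\lfloor\log_2(T/L)\rfloor-1$. Let $\Theta_T$ be the set of directions which satisfy (a) and (b), and for which at most $\e m$ integers in $[1,m]$ are exceptional. By Markov's inequality, $\Theta_T$ has measure at least $1-6\e$ for large $T$.

Let $B$ be as in the theorem. Among the directions occurring in $B$, choose a maximal family whose mutual distances exceed $4^{-m-1}$. Let $N$ be its size. For a member $\theta$, let $N_j(\theta)$ be the number of members within distance $4^{-j}$ of $\theta$. Then $N_{m+1}=1$. By \eqref{e:direction}, $N_j(\theta)=N_{j+1}(\theta)$ whenever $j\le m$ is not exceptional for $\theta$.

An interval of length $2\cdot4^{-j}$ splits into eight intervals of length $4^{-j-1}$. Exchanging the order of summation shows that the average of $N_j/N_{j+1}$ over the family is at most $8$. In the same way the average of $N/N_1$ is bounded. Write
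$$\log N=\log(N/N_1)+\sum_{j=1}^m\log(N_j/N_{j+1}),$$
use $\log x\le\log(1/\e)+\e x$ at the exceptional levels, and average over the family. This gives
$$\log N\le C+\e m\log(1/\e)+8\e m .$$

The directions occurring in $B$ thus lie in $T^{O(\e\log(1/\e))}$ intervals of length $O(T^{-2})$. Fix $z_0\in B$ and apply \eqref{e:position} with $G(s)=f(\phi_sz_0)$. In each direction, $B$ has area at most $T^{-1+4\e}$. So $B$ has measure at most $T^{-3+O(\e\log(1/\e))}$, with an absolute constant in the exponent. Taking $\e$ small finishes the proof. \qed

\section{Rational and typical polygons}
In the next lemma the partition and the radius depend on $f$ only through its size and its oscillation. This is the uniformity needed for Theorem \ref{t2}.

\begin{lemma}\label{l:cover}
Let $Q$ be a non-integrable rational polygon. Let $f$ be a function on its unfolding as in Theorem \ref{t4}, and suppose that the mean of $f^2$ is at least $v>0$. Let $\xi$ be a partition of the phase space on whose atoms $f$ varies by at most $v/10$. Then
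$$\liminf_{T\to\infty}\frac{\log P_Q(\xi,T,v/10)}{\log T}\ge3 .$$
\end{lemma}

\begin{proof}
Rescaling $Q$ only rescales time, so we may assume that $X$ has area one. As $\phi^\theta$ is ergodic for almost every $\theta$, the set $Z_T=\{z:\cor_T(z,z)\ge9v/10\}$ has measure tending to one. If $z\in Z_T$ and $d_T(z,z')\le v/10$, then
$$\cor_T(z,z')\ge\frac{9v}{10}-\frac v{10}-\frac{2v}{10}\ge\frac v2 .$$
Apply Theorem \ref{t4} with $c=v/2$ and with $\delta$ small compared with the length of $I$. A cover as in the definition of $P_Q$ meets $Z_T\cap(X\times\Theta_T)$ in $\mu$-measure at least $1/2$. Each of its members meets this set in $\mu$-measure $O(T^{-3+\delta})$. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose that $Q$ is not integrable. Then $X$ has a cone point of angle at least $4\pi$. Near it there are two disjoint discs which develop onto the same disc of the plane. Every linear character takes equal values at corresponding points of these discs. Let $f$ be a Lipschitz bump on one disc minus the same bump on the other. Lemma \ref{l:cover} gives $\underline h(Q)\ge3$, and Theorem \ref{t1} gives $\overline h(Q)\le3$.

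Suppose that $Q$ is integrable, so that $X$ is a torus. Orbits starting in a box of size $\eta\times\eta\times\eta/T$ in $X\times I$ stay $O(\eta)$-close during $[0,T]$. The last paragraph of the proof of Theorem \ref{t1} gives $P_Q(\xi,T,\e)=O(T)$.

Conversely, let $\xi$ be a partition on whose atoms a non-trivial character $e^{2\pi ik\cdot p}$ is almost constant. Along an orbit this character rotates with frequency $k\cdot(\cos\theta,\sin\theta)$. If two orbits are $d_T$-close, their frequencies differ by $O(1/T)$. Away from the critical points of the frequency, this confines $\theta$ to a set of measure $O(1/T)$. Hence $P_Q(\xi,T,\e)\ge T/C$ for small $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For $k\ge1$ let $\mathcal U_k$ be the open set of $\ell$-gons contained in $(-k,k)^2$ on which the abscissa $x_1$ has variance greater than $1/k$. These sets cover the space of $\ell$-gons. Put $v_k=1/(4k^3)$ and $\e_k=v_k/10$. Let $\xi_k$ partition the phase space according to the position of the foot point in a fixed grid of vertical strips of width $\e_k$.

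Let $Q\in\mathcal U_k$ be rational with $N\ge7$. Such polygons are dense in $\mathcal U_k$. The integer classes in the tautological plane of the unfolding form a discrete group invariant under the rotation by $2\pi/N$. This group must be trivial. So $Q$ is not integrable, and the only linear characters are the constants.

Let $\bar x_1$ be the mean of $x_1$ on $Q$. The function $(x_1-\bar x_1)/(2k)$ lifts to a function $f$ on $X$ which satisfies the hypotheses of Lemma \ref{l:cover} with $v=v_k$ and $\xi=\xi_k$. Therefore
\begin{equation}\label{e:uniform}
P_Q(\xi_k,T,\e_k)\ge T^{3-o(1)}\qquad(T\to\infty).
\end{equation}

Now fix $T$ and let $Q'\to Q$. The Liouville measures converge in total variation. For almost every $z$, its orbit in $Q'$ converges to its orbit in $Q$ on $[0,T]$, and the latter spends no time on the lines of the grid. So, outside a set of measure tending to zero, the two $\xi_k$-names of $z$ differ on a proportion at most $\e_k/4$ of $[0,T]$. It follows that, for all $Q'$ close to $Q$,
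\begin{equation}\label{e:open}
P_{Q'}(\xi_k,T,\e_k/2)\ge P_Q(\xi_k,T,\e_k).
\end{equation}

Let $\mathcal V_{k,i}$ be the interior of the set of $Q\in\mathcal U_k$ for which
$$P_Q(\xi_k,T,\e_k/2)\ge T^{3-1/i}\quad\text{for some }T\ge i .$$
By \eqref{e:uniform} and \eqref{e:open}, $\mathcal V_{k,i}$ is dense in $\mathcal U_k$. Hence
$$\mathcal G=\bigcap_{k,i\ge1}\Big(\mathcal V_{k,i}\cup\big(\overline{\mathcal U_k}\big)^c\Big)$$
is a dense $G_\delta$ set. If $Q\in\mathcal G$, choose $k$ with $Q\in\mathcal U_k$. Then $Q\in\mathcal V_{k,i}$ for every $i$, so $\overline h(Q)\ge3$. Theorem \ref{t1} gives equality.
\end{proof}

\end{document}
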